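\documentclass{amsart}

\usepackage{amsmath, amssymb, amsfonts}

\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Minimal Calabi dream surfaces]{The degenerate $\cJ$-functional and the classification of minimal Calabi dream surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimal K\"ahler surface of nonnegative Kodaira dimension has a constant scalar curvature metric in every K\"ahler class if and only if all of its contractible curves contract to log canonical singularities. This answers, for minimal surfaces, a question of Chen and Cheng. The main step is an estimate for a $\cJ$-functional whose twisting form degenerates along a divisor.
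\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact K\"ahler surface, $\chi_0$ a K\"ahler metric on $M$ and $L=[\chi_0]$ its class. Put $\chi_\varphi=\chi_0+dd^c\varphi$ and $\omega_0=-\mathrm{Ric}(\chi_0)$, so that $\omega_0$ represents the canonical class $K_M$. The constant scalar curvature K\"ahler (cscK) metrics in $L$ are the critical points of the \emph{Mabuchi energy}. By a formula of Chen \cite{Ch}, this is the sum of an entropy and a $\cJ$-functional:
\begin{equation}\label{chen}
\cM(\varphi)=\int_M \log\frac{\chi_\varphi^2}{\chi_0^2}\,\chi_\varphi^2+\cJ(\varphi),
\end{equation}
where
$$
\cJ(\varphi)=\int_M\varphi\,\omega_0\wedge(\chi_\varphi+\chi_0)-\frac{c_0}{3}\int_M\varphi\,(\chi_\varphi^2+\chi_\varphi\wedge\chi_0+\chi_0^2),\qquad c_0=\frac{2K_M\cdot L}{L^2}.
$$
Chen--Cheng \cite{CC} proved that $L$ contains a cscK metric whenever $\cM$ is proper. They called $M$ a \emph{Calabi dream surface} if every K\"ahler class on $M$ contains an extremal metric in the sense of Calabi \cite{Ca}, and they asked how large this family of surfaces is.

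Their examples come from the condition
\begin{equation}\label{cone}
c_0L-K_M>0.
\end{equation}
When $K_M$ is ample, (\ref{cone}) implies that $\cJ$ is bounded below \cite{Ch, W} and that $\cM$ is proper \cite{SW1}. A boundary case was treated in \cite{FLSW}. Song--Weinkove \cite{SW2} allowed the twisting form in $\cJ$ to degenerate along a divisor, and so obtained properness under (\ref{cone}) on all minimal surfaces of general type. Condition (\ref{cone}) is automatic in the absence of \emph{negative curves}, that is, irreducible curves $\Gamma$ with $\Gamma^2<0$ \cite{Do}. Hence surfaces with $K_M>0$ and no negative curves are Calabi dream surfaces \cite{CC}. By \cite{SW2}, $(-2)$-curves do no harm.

As soon as there is a negative curve with $K_M\cdot\Gamma>0$, condition (\ref{cone}) fails for some $L$. Existence of cscK metrics is then known in parts of the K\"ahler cone: near a nef canonical class \cite{JSS, SD}, under hypotheses on the $\alpha$-invariant \cite{LSY, Der}, and near certain boundary classes \cite{AP, BJT}. In the opposite direction, Ross \cite{R} found unstable classes on products of curves, and Panov--Ross \cite{PR} showed that a contractible divisor of arithmetic genus at least two always destabilizes some polarization. There is now a theory of the J-equation without (\ref{cone}) \cite{DMS, Liu}, and the existence of a cscK metric in a given polarization has been identified with uniform K-stability \cite{Tr}. To our knowledge, it has remained open which surfaces have such a metric in every class.

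In this paper we settle this for minimal surfaces. A finite union $S$ of irreducible curves is \emph{exceptional} if its intersection matrix is negative definite. There is then a unique $\mathbb{Q}$-divisor $\Delta_S$ supported on $S$ with $(K_M+\Delta_S)\cdot\Gamma=0$ for every component $\Gamma$ of $S$. Let $\pi:Y\to M$ be a log resolution of $S$ and define $\Delta$ by
\begin{equation}\label{Delta}
K_Y+\Delta=\pi^*(K_M+\Delta_S).
\end{equation}
We call $S$ \emph{log canonical} if all coefficients of $\Delta$ are at most $1$. Equivalently, contracting $S$ produces only log canonical singularities. These are the quotient singularities, the simple elliptic singularities and cusps, and the finite quotients of the last two. Their dual graphs are listed in \cite[Section 4.1]{KM}.

Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a minimal compact K\"ahler surface of nonnegative Kodaira dimension. The following are equivalent.
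\begin{enumerate}
\item[(i)] $M$ is a Calabi dream surface.
\item[(ii)] Every K\"ahler class on $M$ contains a cscK metric.
\item[(iii)] The Mabuchi energy is bounded below on every K\"ahler class.
\item[(iv)] Every exceptional curve $S\subset M$ is log canonical.
\end{enumerate}
\end{theorem}

We do not assume that $M$ is projective or that the classes are rational. The remaining minimal K\"ahler surfaces are $\mathbb{P}^2$ and the ruled surfaces $\mathbb{P}(E)\to\Sigma$, whose extremal classes are known (see \cite{Ca, ACGT} and the references there). The dream surfaces among them are $\mathbb{P}^2$, those with $E$ polystable, and those with $E$ decomposable and $\Sigma$ of genus at most one. So Theorem \ref{main} completes the classification of minimal Calabi dream surfaces.

The existence part of Theorem \ref{main} follows from a criterion for a single class. Under the hypotheses of the theorem $K_M$ is nef. Since $(c_0L-K_M)^2=K_M^2\ge0$ and $(c_0L-K_M)\cdot L=K_M\cdot L\ge0$, the class in (\ref{cone}) is pseudoeffective and has a Zariski decomposition
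\begin{equation}\label{zariski}
c_0L-K_M=Q+N.
\end{equation}
Here $Q$ is nef, and $N$ is an effective $\mathbb{R}$-divisor with exceptional support whose components are orthogonal to $Q$. The pair $(M,N)$ is \emph{klt} if $|s_N|^{-2}$ is integrable, where $|s_N|$ is the norm of a defining section of $N$.

\begin{theorem}\label{klt}
Let $M$ be a compact K\"ahler surface with $K_M$ nef, and let $L$ be a K\"ahler class. If $(M,N)$ is klt, with $N$ as in (\ref{zariski}), then $L$ contains a cscK metric and the Mabuchi energy is proper on $L$.
\end{theorem}

The surface results of \cite{SW1, FLSW, SW2} quoted above fall under the case $N=0$. If $M$ has just one negative curve $\Gamma$, smooth of genus $g$, then Theorem \ref{klt} applies when $c_0L\cdot\Gamma>2g-2$, whereas (\ref{cone}) requires $c_0L\cdot\Gamma>2g-2+|\Gamma^2|$.

\begin{corollary}\label{cor}
Let $M$ be as in Theorem \ref{main}. Assume that its negative curves are pairwise disjoint, or that $M$ is projective with Picard number two. Then $M$ is a Calabi dream surface if and only if each negative curve is smooth rational, smooth elliptic, or rational with a single node and no other singularity.
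\end{corollary}

For example, a very general surface of degree $d\ge5$ in $\mathbb{P}^3$ containing a line has Picard number two \cite{Lo}, and the line is its only negative curve. It is therefore a Calabi dream surface, although (\ref{cone}) fails on an open set of classes. On the other hand, a smooth quintic containing a cuspidal plane cubic is never a Calabi dream surface, although this curve has arithmetic genus one.

Minimality cannot be removed from Theorem \ref{main}.

\begin{proposition}\label{nonminimal}
Condition (iii) implies condition (iv) on every compact K\"ahler surface. However, there is a blow-up of a K3 surface on which (iv) holds and (iii) fails.
\end{proposition}

The proof of Theorem \ref{klt} builds on the strategy of \cite{SW2}: let the twisting form degenerate along a divisor, bound $\cJ$ below by Chen's device of completing the square, and get properness from the entropy. We push the degeneration further and replace $\omega_0$ by the current $\omega_0-dd^c\log|s_N|^2$. The klt condition allows the entropy to pay for this change. The new current is negative along $N$, so the J-flow and its maximum principle are not available. Instead we cut a geodesic ray into slices and complete the square in the cohomology class of each slice.

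Slicing a ray by its Legendre transform is due to Ross--Witt Nystr\"om \cite{RWN}. The slope formulas in Lemma \ref{slope} are variants of formulas in \cite{RWN, DX, X}, and we prove the version that we need. The decomposition (\ref{zariski}) governs the singularities of the J-equation in \cite{DMS}. Reference measures with klt poles are used in Chen's formula in \cite{BJT}. The implication from (iii) to (iv) follows the pattern of \cite{PR} and of Odaka's theorem \cite{O} that K-semistable varieties are semi-log canonical.

Section \ref{estimates} contains the estimates, the key one being Proposition \ref{mainprop}. The results stated above are deduced from them in Section \ref{proofs}.

We end with notation and some standard facts. We take $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and $\mathrm{Ric}(\chi)=-dd^c\log\chi^2$. The letter $C$ denotes a constant independent of the potential and of $t$. Let $\cC\subset H^{1,1}(M,\mathbb{R})$ be the component of $\{\alpha^2>0\}$ that contains the K\"ahler classes. Nef classes lie in $\overline\cC$, classes in $\overline\cC$ are pseudoeffective, and a closed positive $(1,1)$-current with no mass on curves has a nef class \cite{Bo}. A class in $\cC$ which is positive on every curve is K\"ahler \cite{Bu, La}. Finally, we use the \emph{negativity lemma}: if a divisor supported on an exceptional curve $S$ has negative intersection with each component of $S$, then its coefficient on each component is positive.

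\section{Estimates for the degenerate $\cJ$-functional}\label{estimates}

We need the functionals both on $M$ and on its blow-ups. So let $Y$ be a compact K\"ahler surface, $\chi\ge0$ a smooth closed $(1,1)$-form with class $L$, and $\omega$ a smooth closed real $(1,1)$-form with $2[\omega]\cdot L=cL^2$. For a bounded $\chi$-plurisubharmonic ($\chi$-psh) function $\varphi$, write $\chi_\varphi=\chi+dd^c\varphi$ and
\begin{gather*}
\cI(\varphi)=\frac13\int_Y\varphi\,(\chi_\varphi^2+\chi_\varphi\wedge\chi+\chi^2),\\
\cI_\eta(\varphi)=\frac12\int_Y\varphi\,\eta\wedge(\chi_\varphi+\chi),\qquad
\cI_\Gamma(\varphi)=\frac12\int_\Gamma\varphi\,(\chi_\varphi+\chi).
\end{gather*}
Here $\eta$ is a smooth closed real $(1,1)$-form and $\Gamma$ is an irreducible curve. Integrals over $\Gamma$ are taken on its normalization. Put $\cJ=2\cI_\omega-c\,\cI$.

Let $G=\sum a_i\Gamma_i$ be an effective $\mathbb{R}$-divisor. Choose defining sections $s_i$ of the $\Gamma_i$ and Hermitian metrics with $|s_i|\le1$ and curvature forms $R_i$. Put $\log|s_G|^2=\sum a_i\log|s_i|^2$ and
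$$
\cN_G(\varphi)=-\int_Y\log|s_G|^2\,\chi_\varphi^2\ge0,\qquad \cJ_G=\cJ+\cN_G.
$$
Since $\chi_\varphi^2-\chi^2=dd^c\varphi\wedge(\chi_\varphi+\chi)$ and $dd^c\log|s_i|^2=[\Gamma_i]-R_i$, integration by parts gives
\begin{equation}\label{parts}
\cN_G(\varphi)=\cN_G(0)+2\sum_i a_i\big(\cI_{R_i}(\varphi)-\cI_{\Gamma_i}(\varphi)\big).
\end{equation}
For bounded $\varphi$ this is justified by decreasing approximation \cite[Chapter III, Sections 3--4]{Dem}. Thus, up to a constant, $\cJ_G$ is the $\cJ$-functional of the current $\omega-dd^c\log|s_G|^2$.

A \emph{bounded ray} is a family $(u_t)_{t\ge0}$ such that $(x,z)\mapsto u_{\mathrm{Re}\,z}(x)$ is $\chi$-psh on $Y\times\{\mathrm{Re}\,z>0\}$ and $-at\le u_t\le0$ for some $a>0$. The main result of this section is the following.

\begin{proposition}\label{mainprop}
Let $(Y,\chi,\omega)=(M,\chi_0,\omega_0)$ with $K_M$ nef, and let $N$ be as in (\ref{zariski}). Then every bounded ray satisfies
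$$
\lim_{t\to\infty}\frac{\cJ_N(u_t)}{t}\ge0.
$$
\end{proposition}

We first express the limit as an integral over slices. For each $x$, the function $t\mapsto u_t(x)$ is convex with slopes in $[-a,0]$. Define the \emph{slices}
$$
\psi_\tau=\inf_{t>0}(u_t+\tau t),\qquad 0\le\tau\le a.
$$
By Kiselman's minimum principle, $\psi_\tau$ is $\chi$-psh or identically $-\infty$. It is increasing and concave in $\tau$, we have $\psi_a=0$, and $u_t=\sup_\tau(\psi_\tau-\tau t)$ at every point.

For a $\chi$-psh function $\psi$, let $\langle\cdot\rangle$ denote the non-pluripolar product \cite{BEGZ}. Let $P(\psi)$ be the cohomology class of the closed positive current $\langle\chi_\psi\rangle$, and set
$$
m(\psi)=\int_Y\langle\chi_\psi^2\rangle,\qquad m_\Gamma(\psi)=\int_\Gamma\langle\chi_{\psi|_\Gamma}\rangle.
$$
We put $m_\Gamma(\psi)=0$ if $\psi|_\Gamma\equiv-\infty$, and all three quantities equal to zero if $\psi\equiv-\infty$.

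\begin{lemma}\label{slope}
Along a bounded ray, the limits of $\cI(u_t)/t$, $\cI_\eta(u_t)/t$ and $\cI_\Gamma(u_t)/t$ as $t\to\infty$ are, respectively,
$$
\int_0^a\big(m(\psi_\tau)-L^2\big)d\tau,\quad
\int_0^a\big(P(\psi_\tau)-L\big)\cdot[\eta]\,d\tau,\quad
\int_0^a\big(m_\Gamma(\psi_\tau)-L\cdot\Gamma\big)d\tau.
$$
Consequently
\begin{equation}\label{slopeJ}
\lim_{t\to\infty}\frac{\cJ_G(u_t)}{t}=\int_0^a\Phi_G(\psi_\tau)\,d\tau,
\end{equation}
where
$$
\Phi_G(\psi)=2P(\psi)\cdot([\omega]+G)-c\,m(\psi)-2\sum_ia_i\,m_{\Gamma_i}(\psi).
$$
\end{lemma}

\begin{proof}
By linearity we may assume that $\eta$ is K\"ahler. For $\cI_\Gamma$ we work on the normalization of $\Gamma$, noting that forming slices commutes with restriction. Let $\cE$ be one of the three functionals. Let $\mu(\psi)$ be the corresponding measure $\langle\chi_\psi^2\rangle$, $\eta\wedge\langle\chi_\psi\rangle$ or $\langle\chi_{\psi|_\Gamma}\rangle$, with total mass $|\mu(\psi)|$, and put $v=|\mu(0)|$. We use two standard properties \cite{BEGZ}. First, $\mu$ is local in the plurifine topology. Second, for bounded $w,w'$,
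\begin{equation}\label{concave}
\int(w-w')\,\mu(w)\le\cE(w)-\cE(w')\le\int(w-w')\,\mu(w').
\end{equation}
In particular $\cE$ is increasing, and $\cE(w+b)=\cE(w)+bv$ for constants $b$.

Take a partition $0=\tau_0<\dots<\tau_k=a$, with $h_j=\tau_{j+1}-\tau_j$ and $h=\max h_j$. For $t>0$ define
$$
f_j=\psi_{\tau_j}-\tau_jt,\qquad w_j=\max_{i\ge j}f_i.
$$
The $w_j$ are bounded, and $w_k=-at$. Since $\psi_\tau$ increases with $\tau$,
\begin{equation}\label{sandwich}
w_0\le u_t\le w_0+ht,\qquad 0\le w_j-w_{j+1}\le h_jt.
\end{equation}
The difference $w_j-w_{j+1}$ vanishes outside the plurifine open set $U=\{f_j>w_{j+1}\}$. On $U$ we have $w_j=f_j$. We also have $w_{j+1}=f_{j+1}$ on $U$, because $\psi_\tau-\tau t$ is concave in $\tau$ and $f_j>f_{j+1}$ there. Finally, $w_{j+1}\le-\tau_{j+1}t$ everywhere, so $f_j-w_{j+1}\ge\psi_{\tau_j}+h_jt$. Locality and (\ref{concave}) now give
$$
\int\Big(h_j+\frac{\psi_{\tau_j}}{t}\Big)_+\mu(\psi_{\tau_j})\le\frac{\cE(w_j)-\cE(w_{j+1})}{t}\le h_j\,|\mu(\psi_{\tau_{j+1}})|.
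$$
The measure $\mu(\psi_{\tau_j})$ does not charge $\{\psi_{\tau_j}=-\infty\}$. So the left side tends to $h_j|\mu(\psi_{\tau_j})|$ as $t\to\infty$. As the partition is arbitrary, this shows in particular that $|\mu(\psi_\tau)|$ is increasing in $\tau$.

Sum over $j$ and use (\ref{sandwich}) and $\cE(w_k)=-atv$. We obtain
\begin{align*}
\liminf_{t\to\infty}\frac{\cE(u_t)}t&\ge\sum_jh_j|\mu(\psi_{\tau_j})|-av,\\
\limsup_{t\to\infty}\frac{\cE(u_t)}t&\le\sum_jh_j|\mu(\psi_{\tau_{j+1}})|-av+hv.
\end{align*}
These are Riemann sums of a bounded monotone function, and letting $h\to0$ gives the three limits. Formula (\ref{slopeJ}) follows from (\ref{parts}) and $2[\omega]\cdot L=cL^2$.
\end{proof}

We will twice use the following example. If $\psi\le0$ is $\chi$-psh, then $\max(\psi,-t)$ is a bounded ray with $a=1$, and its slices are
\begin{equation}\label{simple}
\psi_\tau=(1-\tau)\psi,\qquad 0\le\tau<1.
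\end{equation}

Next we bound the masses of a slice by intersection numbers.

\begin{lemma}\label{masses}
Let $\psi$ be $\chi_0$-psh on $M$ and let $P=P(\psi)$. Then $P$ is nef, $L-P$ is pseudoeffective, and
$$
m(\psi)\le P^2,\qquad m_\Gamma(\psi)\le\min(L\cdot\Gamma,\,P\cdot\Gamma)
$$
for every irreducible curve $\Gamma$.
\end{lemma}

\begin{proof}
The current $\langle\chi_\psi\rangle$ has no mass on curves, so $P$ is nef. The current $\chi_\psi-\langle\chi_\psi\rangle$ is closed and positive, so $L-P$ is pseudoeffective.

By the log-concavity theorem of Darvas--Di Nezza--Lu \cite{DDL}, closed positive $(1,1)$-currents satisfy $\big(\int\langle T_1\wedge T_2\rangle\big)^2\ge\int\langle T_1^2\rangle\int\langle T_2^2\rangle$. Apply this to $\chi_\psi$ and a K\"ahler form in the class $\alpha=P+\ve L$. Since $P\cdot\alpha\le\alpha^2$, we get $m(\psi)\le(P\cdot\alpha)^2/\alpha^2\le P\cdot\alpha$. Now let $\ve\to0$.

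The bound $m_\Gamma(\psi)\le L\cdot\Gamma$ is clear. If $\psi|_\Gamma\equiv-\infty$, the other bound holds because $P$ is nef. Otherwise, normalize $\psi\le0$ and consider the ray $\max(\psi,-t)$. By (\ref{simple}),
$$
P(\psi_\tau)=\tau L+(1-\tau)P,\qquad m_\Gamma(\psi_\tau)=\tau L\cdot\Gamma+(1-\tau)m_\Gamma(\psi).
$$
Then (\ref{parts}) and Lemma \ref{slope} give
$$
P\cdot\Gamma-m_\Gamma(\psi)=\lim_{t\to\infty}\frac{\cN_\Gamma(\max(\psi,-t))}{t}\ge0. \qedhere
$$
\end{proof}

We now complete the square. For any classes $P$ and $\theta$,
\begin{equation}\label{square}
c_0\,(2P\cdot\theta-c_0P^2)=\theta^2-(c_0P-\theta)^2.
\end{equation}
This is the cohomological form of the identity that turns the J-equation into a Monge--Amp\`ere equation in \cite{Ch, SW2}. We use it with two different twisting classes, $K_M$ and $K_M+N$. The point is that one of the two always gives the bound we need.

\begin{lemma}\label{dichotomy}
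Assume that $K_M$ is nef. Let $P$ be a nef class with $L-P$ pseudoeffective. Then
\begin{equation}\label{dich}
2P\cdot(K_M+N)-c_0P^2\ge2\min(L\cdot N,\,P\cdot N).
\end{equation}
\end{lemma}

\begin{proof}
If $2P\cdot K_M\ge c_0P^2$, the left side of (\ref{dich}) is at least $2P\cdot N$ and we are done. So assume $2P\cdot K_M<c_0P^2$. Then $c_0>0$. Put $\alpha=c_0P-K_M$. By (\ref{square}) with $\theta=K_M$ we have $\alpha^2>K_M^2\ge0$. Also $\alpha\cdot P>P\cdot K_M\ge0$. Hence $\alpha\in\cC$.

Now put
$$
\beta=\alpha-N=Q-c_0(L-P).
$$
We claim that $\beta^2\le Q^2$. Since $Q$ is nef, we may assume $\beta^2>0$, so that $\beta\in\cC$ or $-\beta\in\cC$. In the second case $N=\alpha+(-\beta)$ would lie in the convex cone $\cC$, which contradicts $N^2\le0$. So $\beta\in\cC$. As $Q-\beta$ is pseudoeffective, the nef class $Q$ is nonzero, and
$$
0<Q\cdot\beta\le Q^2.
$$
The Hodge index theorem gives $Q^2\beta^2\le(Q\cdot\beta)^2\le(Q^2)^2$, which proves the claim.

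Finally apply (\ref{square}) with $\theta=K_M+N$, first to $P$ and then to $L$:
$$
c_0\,(2P\cdot\theta-c_0P^2)=\theta^2-\beta^2\ge\theta^2-Q^2=c_0\,(2L\cdot\theta-c_0L^2)=2c_0\,L\cdot N. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
If a slice $\psi$ is identically $-\infty$, then $\Phi_N(\psi)=0$. Otherwise let $P=P(\psi)$. Since $c_0\ge0$, Lemma \ref{masses} gives
$$
\Phi_N(\psi)\ge2P\cdot(K_M+N)-c_0P^2-2\min(L\cdot N,\,P\cdot N),
$$
and this is nonnegative by Lemma \ref{dichotomy}. Now use (\ref{slopeJ}).
\end{proof}

The same slope formula gives an estimate in the other direction. Recall that (\ref{chen}) extends $\cM$ to bounded $\chi_0$-psh functions, and that the extension has the same infimum \cite{BDL1}. The following is a version of the slope obstruction used in \cite{R, PR}, and it holds on any compact K\"ahler surface.

\begin{lemma}\label{unstable}
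Let $\pi:Y\to M$ be a composition of point blow-ups, possibly the identity. Let $D$ be an effective $\mathbb{R}$-divisor on $Y$ whose support $B$, regarded as a reduced divisor, contains the exceptional locus of $\pi$. Put $P_s=\pi^*L-sD$. If $P_1$ is K\"ahler and
\begin{equation}\label{negative}
\int_0^1\big(2P_s\cdot(K_Y+B)-c_0P_s^2\big)\,ds<0,
\end{equation}
then the Mabuchi energy is unbounded below on $L$.
\end{lemma}

\begin{proof}
Take $\chi=\pi^*\chi_0$ and $\omega=\pi^*\omega_0$. Choose a K\"ahler form $\gamma\in P_1$ and a function $\rho\le0$ with $\chi+dd^c\rho=\gamma+[D]$. Then $\rho-\log|s_D|^2$ is smooth. The functions
$$
v_t=\log(e^\rho+e^{-t})
$$
are continuous, $\chi$-psh and constant on $B$. So they descend to bounded $\chi_0$-psh functions on $M$. With $\lambda=e^\rho/(e^\rho+e^{-t})$, we have on $Y\setminus B$
$$
\chi_{v_t}=(1-\lambda)\chi+\lambda\gamma+\lambda(1-\lambda)\frac{\sqrt{-1}}{2\pi}\,\partial\rho\wedge\overline\partial\rho.
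$$
Hence $\chi_{v_t}^2\le C(1+|\partial\rho|_\gamma^2)\gamma^2\le C|s_B|^{-2}\gamma^2$ there, and $\chi_{v_t}^2$ has no mass on $B$. Also $\chi^2\ge C^{-1}|s_{K_{Y/M}}|^2\gamma^2$, where $K_{Y/M}$ is the relative canonical divisor. Put $G=B+K_{Y/M}$, an effective divisor with support $B$. The entropy of $v_t$ is then at most $\cN_G(v_t)+C$.

Let $u_t=\max(\rho,-t)$. Since $0\le v_t-u_t\le\log2$, it follows from (\ref{parts}) and (\ref{concave}) that
$$
\cM(v_t)\le\cJ_G(v_t)+C\le\cJ_G(u_t)+C.
$$
By (\ref{simple}), the slices of $u_t$ are $s\rho$ with $s=1-\tau\in(0,1]$. We have $\langle\chi_{s\rho}\rangle=(1-s)\chi+s\gamma$, so $P(s\rho)=P_s$ and $m(s\rho)=P_s^2$. Moreover $m_\Gamma(s\rho)=0$ for each component $\Gamma$ of $B$. Since $\pi^*K_M+G=K_Y+B$, formula (\ref{slopeJ}) shows that $\cJ_G(u_t)/t$ tends to the integral in (\ref{negative}). Thus $\cM(v_t)\to-\infty$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

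We pass from rays to metrics by the following theorem.

\begin{theorem}[Chen--Cheng \cite{CC}, Darvas--Lu \cite{DL}]\label{geodesic}
Suppose there is $\delta>0$ such that
$$
\lim_{t\to\infty}\frac{\cM(u_t)}{t}\ge\delta\lim_{t\to\infty}\frac{-\cI(u_t)}{t}
$$
for every weak geodesic ray of bounded $\chi_0$-psh functions with $u_0=0$ and $\sup_Mu_t=0$. Then $L$ contains a cscK metric.
\end{theorem}

In \cite{DL} the inequality is required only for $C^{1,\bar1}$ rays normalized by $\cI=0$, with the growth rate of the $d_1$-distance modulo automorphisms on the right. The hypothesis above implies that one. Indeed, $\sup_Mu_t$ and $\inf_Mu_t$ are linear along a bounded geodesic ray \cite{Da}, and $d_1\big(0,u-\cI(u)/L^2\big)\le-C\,\cI(u)$ for $u\le0$. The linearity also shows that the rays in Theorem \ref{geodesic} are bounded rays in the sense of Section \ref{estimates}.

We also recall that a compact K\"ahler surface with $K_M$ nef is not ruled. So it has no nonzero holomorphic vector field with a zero, and $\mathrm{Aut}_0(M)$ is compact \cite{Fu}.

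\medskip

\noindent{\it Proof of Theorem \ref{klt}.}
Since $(M,N)$ is klt, a log resolution shows that $|s_N|^{-2}\in L^p$ for some $p>1$. By Tian's estimate \cite{T}, there is $\alpha>0$ with $\int_Me^{-\alpha\varphi}\chi_0^2\le C$ for all $\chi_0$-psh $\varphi$ with $\sup_M\varphi=0$. Put $\delta=\alpha(1-1/p)$. By H\"older's inequality,
$$
\int_M|s_N|^{-2}e^{-\delta\varphi}\,\chi_0^2\le C
$$
for all such $\varphi$. If $\varphi$ is also bounded, Jensen's inequality gives
$$
\int_M\log\frac{\chi_\varphi^2}{\chi_0^2}\,\chi_\varphi^2\ge\cN_N(\varphi)-\delta\int_M\varphi\,\chi_\varphi^2-C.
$$
By (\ref{concave}), $\int_M\varphi\,\chi_\varphi^2\le\cI(\varphi)$. Therefore
$$
\cM(\varphi)\ge\cJ_N(\varphi)-\delta\,\cI(\varphi)-C.
$$
Together with Proposition \ref{mainprop}, this verifies the hypothesis of Theorem \ref{geodesic}. So $L$ contains a cscK metric. By \cite{BDL2}, $\cM$ is then proper modulo $\mathrm{Aut}_0(M)$, and hence proper, since this group is compact. \qed

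\bigskip

\noindent{\it Proof of Theorem \ref{main}.}
The gradient of the scalar curvature of an extremal metric is a holomorphic vector field with zeros, and so it vanishes here. Thus (i) and (ii) are equivalent. A cscK metric minimizes $\cM$ \cite{BB}, so (ii) implies (iii).

\smallskip

\emph{(iv) implies (ii).} Let $L$ be a K\"ahler class. By Theorem \ref{klt} it suffices to show that $(M,N)$ is klt. We may assume $N\ne0$. Then $c_0>0$, since $c_0=0$ forces the nef class $K_M$ to vanish. Let $S$ be the support of $N$. Each component $\Gamma$ of $S$ has $Q\cdot\Gamma=0$, so
$$
(\Delta_S-N)\cdot\Gamma=-K_M\cdot\Gamma-(c_0L-K_M)\cdot\Gamma=-c_0L\cdot\Gamma<0.
$$
By the negativity lemma, $\Delta_S-N$ has positive coefficients on all components of $S$. Hence $N\le(1-\ve)\Delta_S$ for some $\ve\in(0,1)$. In the notation of (\ref{Delta}),
$$
\pi^*N-K_{Y/M}\le(1-\ve)\Delta-\ve K_{Y/M}.
$$
Since $S$ is log canonical, all coefficients of the left side are at most $1-\ve$. So $(M,N)$ is klt.

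\smallskip

\emph{(iii) implies (iv).} This step does not use that $K_M$ is nef. Suppose that $S$ is exceptional and not log canonical. Take a log resolution $\pi:Y\to M$ by blow-ups over $S$, and let $B=\sum B_i$ be the reduced preimage of $S$. Then $B$ is exceptional. The divisor $\Delta=\sum\delta_iB_i$ of (\ref{Delta}) satisfies $(K_Y+\Delta)\cdot B_i=0$ for all $i$, and we may assume $\delta_1>1$.

Let $D$ be the divisor supported on $B$ with $D\cdot B_1=-1$ and $D\cdot B_i=-\sigma$ for $i\ne1$, where $\sigma>0$. All its coefficients are positive. For $\sigma$ small,
$$
\kappa:=D\cdot(K_Y+B)=D\cdot(B-\Delta)=(\delta_1-1)+\sigma\sum_{i\ne1}(\delta_i-1)>0.
$$

Fix a K\"ahler class $A$ on $M$. Let $G$ be the divisor supported on $S$ such that $A+G$ is orthogonal to every component of $S$. It too has positive coefficients. Put
$$
L_\ve=(1+\ve)A+G,\qquad \ve\ge0,
$$
and let $x>0$ be so small that $xD\le\pi^*G$. For $\ve>0$, the class
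$$
\pi^*L_\ve-xD=(1+\ve)\pi^*A+(\pi^*G-xD)
$$
is positive on each $B_i$ by the choice of $G$ and $D$. The expression on the right shows that it is positive on every other curve and on $\pi^*A$, and then that it has positive square. So it is K\"ahler. In the same way $L_\ve$ is K\"ahler for $\ve>0$, and $L_0^2=L_0\cdot A>0$.

Consider the integral in (\ref{negative}) for the class $L_\ve$ and the divisor $xD$. It is continuous in $\ve\ge0$. Since $\pi^*L_0$ is orthogonal to every $B_i$, its value at $\ve=0$ is
$$
-\kappa x-\frac{2K_M\cdot L_0}{3L_0^2}\,D^2x^2.
$$
Fix $x$ small enough that this is negative. By Lemma \ref{unstable}, the Mabuchi energy is unbounded below on $L_\ve$ for all small $\ve>0$, so (iii) fails. \qed

\bigskip

\noindent{\it Proof of Corollary \ref{cor}.}
Under either hypothesis, each connected component of an exceptional curve is irreducible. In the second case this follows from the Hodge index theorem. For a negative curve $\Gamma$ of arithmetic genus $p_a$, adjunction gives
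$$
\Delta_\Gamma=\Big(1+\frac{2p_a-2}{|\Gamma^2|}\Big)\Gamma.
$$
If $p_a=0$, then $\Gamma$ is smooth and the coefficient is less than $1$, so $\Gamma$ is log canonical. If $p_a\ge2$, the coefficient exceeds $1$, so it is not. If $p_a=1$, then $\Delta_\Gamma=\Gamma$, and $\Gamma$ is log canonical exactly when it is smooth or nodal. Now apply Theorem \ref{main}. \qed

\bigskip

\noindent{\it Proof of Proposition \ref{nonminimal}.}
The first assertion was shown in the proof of Theorem \ref{main}. For the second, let $M_0$ be a K3 surface with N\'eron--Severi lattice $U\oplus E_8$. It has an elliptic fibration with a section $T$ and a single reducible fiber $F$, of type $II^*$. The curve $T$ and the nine components of $F$ are $(-2)$-curves which form a basis of the lattice. Their dual graph is a tree with arms of $1$, $2$ and $6$ vertices attached to a central vertex, and $T$ is the end of the long arm. Deleting any vertex other than $T$ leaves a union of Dynkin diagrams. In this union, $T$ is either the end of a chain or the end of the long arm of $D_9$.

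Each element of the dual basis is an effective divisor supported on $T\cup F$. The element dual to $T$ is $F$. For any other vertex $\Theta$, the remaining nine curves form an exceptional curve, and the class orthogonal to them is $\Theta$ plus an effective combination of them. This class has positive square because the lattice is hyperbolic, so it is a positive multiple of the element dual to $\Theta$.

Let $M$ be the blow-up of $M_0$ at $k$ points of $T$ which lie on smooth fibers. Let $E_1,\dots,E_k$ be the exceptional curves, so $K_M=\sum E_j$. Let $F_j$ be the strict transforms of these smooth fibers, with classes $F-E_j$, and let $B$ be the strict transform of $T\cup F$. We omit pullbacks from the notation.

\smallskip

\emph{Condition (iv) holds.} Let $\Gamma$ be an irreducible curve other than the $E_j$, the $F_j$ and the components of $B$. The class $\Gamma-\sum(\Gamma\cdot E_j)F_j$ is orthogonal to each $E_j$, so it comes from $M_0$. It is nonnegative on $T$ and on the components of $F$, because $F_j$ is disjoint from $B$. It is therefore a nonnegative combination of the dual basis. So $\Gamma$ is numerically an effective combination of the listed curves, and $\Gamma^2\ge0$.

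Thus an exceptional curve $S$ consists of listed curves. It contains no complete fiber. If $F_j\subset S$, then $E_j\not\subset S$, and $F_j$ is a connected component of $S$. It is a smooth elliptic curve and so is log canonical. In the rest of $S$, contract those $E_j$ which occur. What remains is a union of Dynkin diagrams of $(-2)$-curves, except that $T$ may have smaller self-intersection. Since $T$ lies in a chain or at the end of the long arm of a diagram of type $D$, these contract to quotient singularities. Hence $S$ is log canonical.

\smallskip

\emph{Condition (iii) fails for large $k$.} Let $Z$ be the multiple of the class dual to the central vertex for which $Z\cdot F=1$. The central curve has multiplicity $6$ in $F$, so $Z$ has intersection $1/6$ with it. The coefficients of $Z$ along the long arm, from $T$ to the center, are $1,2,\dots,7$. Hence $Z$ is nef, $Z^2=7/6$, and $Z-K_M$ is the class of the strict transform of $Z$. Put
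$$
L=Z+\frac1k\sum_jF_j,\qquad D=F+\frac1k(Z-K_M).
$$
Then $D$ is an effective divisor with support $B$. The class $L$ is nef, since $L\cdot F_j=1-1/k$, and so is $L-D=(1-1/k)Z$. For
$$
P_s=L-sD=\Big(1-\frac sk\Big)Z+\frac{1-s}{k}\sum_jF_j
$$
we have $P_s\cdot K_M=1-s$ and, as $k\to\infty$,
$$
P_s\cdot B\to\frac16,\qquad P_s^2\to\frac76+2(1-s),\qquad \frac{2K_M\cdot L}{L^2}\to\frac{12}{19}.
$$
So the integral in (\ref{negative}) tends to
$$
1+\frac13-\frac{12}{19}\cdot\frac{13}{6}=-\frac{2}{57}.
$$
Fix $k$ large and add a small K\"ahler class to $L$. Then $L$ and $L-D$ are K\"ahler and the integral is still negative. Lemma \ref{unstable}, with $Y=M$, completes the proof. \qed

\begin{remark}
The classification of non-minimal Calabi dream surfaces is not settled here. Proposition \ref{nonminimal} shows that it must involve conditions beyond (iv). In our argument, nefness of $K_M$ enters through Lemma \ref{dichotomy}. We also do not claim that the klt condition of Theorem \ref{klt} is necessary for an individual class. Theorem \ref{main} shows that it holds in every class as soon as every class contains a cscK metric.
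\end{remark}

\end{document}
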